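\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cU}{\mathcal U}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\osp}{\operatorname{osp}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\F}{\operatorname{F}}
\newenvironment{stm}[1]{{\bf #1.\ }\itshape}{\par\medskip}

\begin{document}

\title[The isomorphism problem]{The isomorphism problem for the quotients
by annihilators of Verma modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\fg$ be a complex semisimple Lie algebra or the Lie superalgebra
$\osp(1,2l)$. The annihilation theorems of Duflo and of Gorelik and Lanzmann
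describe the quotient of $\cU(\fg)$ by the annihilator of a Verma module. We
classify these quotients up to isomorphism: each of them determines $\fg$, and
determines the central character up to an automorphism of $\fg$.

For semisimple Lie algebras we also classify them up to Morita equivalence. Two
quotients are Morita equivalent exactly when their parameters are related by an
isomorphism of root systems and an integral translation inside a facet. For
$\mathfrak{sl}(2)$ the two classifications are due to Dixmier and to Hodges. We
make no assumption of regularity, integrality or genericity.

We deform a Morita equivalence along a formal arc of central characters and
compute the traces of all projective modules over the generic fibre. They form
the lattice spanned by the translates of the Weyl dimension polynomial, from
which the root system and the weight can be read off.
\end{abstract}

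\maketitle

\section{Introduction}

Let $\fg=\fg_0\oplus\fg_1$ be a complex semisimple Lie algebra or the Lie
superalgebra $\osp(1,2l)$. Fix a Cartan subalgebra $\fh$ of $\fg_0$. For
$\lambda\in\fh^*$ let $M(\lambda)$ be the Verma module of highest weight
$\lambda-\rho$, let $\chi_\lambda$ be its central character, and put
$$A(\fg,\lambda):=\cU(\fg)/\Ann M(\lambda).$$
These are the quotients of $\cU(\fg)$ by its minimal primitive ideals. For a Lie
algebra, $\Ann M(\lambda)$ is generated by $\ker\chi_\lambda$ by Duflo's
theorem. Gorelik and Lanzmann \cite{GL1} proved that for $\osp(1,2l)$ the same
holds if and only if $\lambda$ is orthogonal to no odd root. We call the other
weights {\em exotic}. For them one more generator is needed \cite{GL2}.

Thus we have generators and relations for the algebras $A(\fg,\lambda)$. In this
article we determine which of them are isomorphic.

Consider first $\fg=\mathfrak{sl}(2)$, and identify the weight lattice with
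$\Z$. Dixmier \cite{D1} proved in 1973 that $A(\fg,\lambda)\cong A(\fg,\mu)$
only for $\mu=\pm\lambda$. Hodges \cite{H2} found the Morita classes by means of
the Hattori--Stallings trace $K_0(A(\fg,\lambda))\to\C$. The primitive quotients
of $\cU(\osp(1,2))$ were studied by Pinczon \cite{Pi}.

In higher rank the trace was computed by Hodges and Holland \cite{HH}, Perets and
Polo \cite{PP}, and Polo \cite{P1}, as a step towards the classification up to
isomorphism and Morita equivalence. Polo \cite{P2} recovered the Dynkin diagram
from the enveloping algebra using its primitive ideals. Tikaradze \cite{T}
obtained related rigidity theorems by reduction modulo large primes. We know of
no earlier classification which covers all weights for a simple Lie algebra of
rank at least two. We prove the following.

\medskip
\noindent\begin{stm}{Theorem A}
Let each of $\fg,\fg'$ be a semisimple Lie algebra or a Lie superalgebra of the
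series $\osp(1,2l)$. The superalgebras $A(\fg,\lambda)$ and $A(\fg',\mu)$ are
isomorphic if and only if some isomorphism $\fg\to\fg'$ carries $\chi_\lambda$
to $\chi_\mu$. If neither weight is exotic, the same holds for isomorphism of
ungraded algebras.
\end{stm}

\noindent\begin{stm}{Theorem B}
Let $\fg,\fg'$ be semisimple Lie algebras. Then $A(\fg,\lambda)$ and
$A(\fg',\mu)$ are Morita equivalent if and only if there is an isomorphism of
root systems $\sigma:\fh^*\to\fh'^*$ such that
\begin{enumerate}
\item[(i)] $\mu-\sigma\lambda$ is an integral weight;
\item[(ii)] for each root $\alpha$ of $\fg'$ with
$\langle\mu,\alpha^\vee\rangle\in\Z$, the integers
$\langle\mu,\alpha^\vee\rangle$ and $\langle\sigma\lambda,\alpha^\vee\rangle$
are both positive, both zero or both negative.
\end{enumerate}
\end{stm}

The trace at a single weight gives only a subgroup of $\C$, and for rational or
very singular $\lambda$ this carries little information. Our idea is to replace
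these numbers by functions of the weight. The proof has five steps.

1) For $\osp(1,2l)$ the size of $A(\fg,\lambda)$ drops at the exotic weights. In
Section~\ref{back} we adjoin the parity operator to $\cU(\fg)$. By the
annihilation theorem, this puts exotic and non-exotic weights into one flat
family.

2) In Section~\ref{defo} we deduce from the Whitehead lemmas that every
deformation of a member of this family comes from moving the central character.
For regular weights of Lie algebras, the infinitesimal form of this statement
also follows from Soergel's computation of Hochschild cohomology \cite{S}. As a
consequence, a Morita equivalence extends from $\lambda$ and $\mu$ to a pair of
formal arcs $x$ and $y$, each with algebraically independent coordinates.

3) In Section~\ref{traces} we find the traces of all projective modules over the
generic point of such an arc. Let $d$ be the Weyl dimension polynomial of
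$\fg_0$. The traces generate the lattice spanned by the $d(x+\eta)$, with $\eta$
in a coset of the weight lattice. The whole lattice appears even if $\lambda$ is
singular. Here we use Hodges' description of $K_0$ at a regular weight
\cite{H1}. The use of trace and Goldie rank together as a Morita invariant is
taken from \cite{H2}; see also \cite{BEG}.

4) Comparing the two lattices shows that $y$ is a rational function of $x$. In
Section~\ref{weyl} we prove that this function is affine, and that its linear
part is an isomorphism of root systems.

5) In Section~\ref{main} we determine the translation part. For an isomorphism it
vanishes, because the free module of rank one is preserved. For a Morita
equivalence it cannot cross a wall, because Goldie ranks are non-negative.

\medskip
{\em Remark.} By \cite{G}, a strongly typical central quotient of the enveloping
algebra of a basic classical Lie superalgebra is Morita equivalent to a central
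quotient of $\cU(\fg_0)$. So Theorem~B gives the Morita classes of these algebras
as well. We do not treat Morita equivalence or ungraded isomorphism at exotic
weights, nor direct sums in which $\osp(1,2l)$ is a proper summand.

\section{Background}\label{back}

Isomorphisms and Morita equivalences are $\C$-linear. Projective modules are
finitely generated right modules, unless we say otherwise.

\subsection{Notation}
Let $\Delta_0$ be the root system of $\fg_0$, and let $\Delta_0^+$ be the set of
positive roots, $N$ their number and $\rho_0$ their half-sum. Let $W$ be the Weyl
group, $P$ the weight lattice and $P^+$ the set of dominant weights in $P$. A
weight $\nu$ is {\em dominant} if no $\langle\nu,\alpha^\vee\rangle$ with
$\alpha\in\Delta_0^+$ is a negative integer. It is {\em regular} if none of these
numbers is zero. Write $M_0(\nu)$ for the Verma module over $\fg_0$ of highest
weight $\nu-\rho_0$, and $\cZ(\fg)$ for the centre of $\cU(\fg)$.

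If $\fg$ is a Lie algebra, put $\Sigma=\{0\}$. If $\fg=\osp(1,2l)$, use the
positive odd roots as a basis of $\fh^*$ and put $\Sigma=\{\pm\frac12\}^l$. In
that case $\fg_0=\mathfrak{sp}(2l)$, $P=\Z^l$, and $\lambda$ is exotic when
$\lambda_1\cdots\lambda_l=0$.

In both cases $M(\lambda)$ has a $\fg_0$-filtration with factors
$M_0(\lambda+\eta)$, $\eta\in\Sigma$. The elements of $\Sigma$ add up to zero,
and $\Lambda:=\Sigma+P$ is a single coset of $P$. Objects attached to $\fg'$
carry a prime.

\subsection{Separation and annihilation}\label{known}
Let $\F(M,M)$ denote the algebra of $\fg_0$-finite linear endomorphisms of a
module $M$. We use the following results. For Lie algebras see \cite{D2,Ja}. For
$\osp(1,2l)$ see \cite{Mu}, \cite[3.1, 6.7.3, 7.1]{GL1} and \cite{GL2}.

\smallskip
(a) As an adjoint module, $\cU(\fg)$ is the tensor product of $\cZ(\fg)$ and a
submodule in which each simple finite dimensional module $V$ has multiplicity
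$\dim V_0$. Here $V_0$ is the zero weight space.

(b) If $\lambda$ is not exotic, then $\Ann M(\lambda)$ is generated by
$\ker\chi_\lambda$. If no $\langle\lambda,\alpha^\vee\rangle$ is rational, then
$A(\fg,\lambda)=\F(M(\lambda),M(\lambda))$, since the two sides have the same
multiplicities, and the algebra $A(\fg_0,\lambda)$ is simple.

(c) Let $\fg=\osp(1,2l)$. The elements of $\cU(\fg)$ which commute with $\fg_0$
and anticommute with $\fg_1$ form a free $\cZ(\fg)$-module of rank one. It has an
even generator $T$ which acts on the highest weight vector of $M(\lambda)$ by
$\lambda_1\cdots\lambda_l$. If $\lambda$ is exotic, then $\Ann M(\lambda)$ is
generated by $\ker\chi_\lambda$ and $T$.

\smallskip
In particular, $A(\fg,\lambda)$ depends only on $\chi_\lambda$, that is, on the
orbit $W\lambda$.

\subsection{A flat family}
If $\fg$ is a Lie algebra, put $H=\cU(\fg)$. If $\fg=\osp(1,2l)$, put
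$$H=\cU(\fg)\rtimes\Z_2=\cU(\fg)\oplus\cU(\fg)\epsilon,\qquad
\epsilon^2=1,\quad \epsilon u\epsilon=(-1)^{|u|}u .$$
This is an ordinary Hopf algebra whose modules are the $\fg$-supermodules. We take
the highest weight vector of $M(\lambda)$ to be even.

Let $Z$ be the centre of $H$. For $\osp(1,2l)$ one has
$Z=\cZ(\fg)\oplus\cZ(\fg)T\epsilon$ by \ref{known}(c). The action on Verma
modules identifies $Z$ with the polynomial algebra $S(\fh)^\Gamma$. Here
$\Gamma=W$ for a Lie algebra, and $\Gamma\subset W$ is the Weyl group of type
$D_l$ for $\osp(1,2l)$. Let $H_\lambda$ be the quotient of $H$ by the ideal
generated by $\Ann_ZM(\lambda)$. From \ref{known}(b),(c) we get
\begin{equation}\label{fibre}
H_\lambda=\begin{cases}
A(\fg,\lambda)&\text{if $\lambda$ is not exotic},\\
A(\fg,\lambda)\rtimes\Z_2&\text{if $\lambda$ is exotic}.
\end{cases}
\end{equation}

\subsubsection{}\label{hopf}
\begin{stm}{Lemma}
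The algebra $H$ is a projective $Z$-module (of infinite rank). For each $\lambda$
the centre of $H_\lambda$ is $\C$, and the Hochschild cohomology groups
$HH^1(H,H_\lambda)$ and $HH^2(H,H_\lambda)$ vanish.
\end{stm}

\begin{proof}
Each isotypic component of $H$ under $\operatorname{ad}\fg_0$ is a $Z$-module. By
\ref{known}(a) it is free of finite rank over $\cZ(\fg)$. Since $Z$ is finite
over $\cZ(\fg)$, the component is a maximal Cohen--Macaulay module over the
polynomial algebra $Z$. Hence it is projective.

The adjoint action of the Hopf algebra $H$ on itself is locally finite, and so
completely reducible. The centre of $H_\lambda$ is the space of invariants of
this action. It is therefore the image of $Z$, which is $\C$.

Finally, $HH^i(H,H_\lambda)=\Ext^i_H(\C,H_\lambda)$ for the adjoint action. So it
suffices to check that $H^1(\fg,V)=H^2(\fg,V)=0$ for each simple finite
dimensional $V$. If $V$ is non-trivial, the Casimir element acts on it by a
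non-zero scalar, and all cohomology vanishes. If $V$ is trivial, we use that
$\fg=[\fg,\fg]$ and that central extensions of $\fg$ split by complete
reducibility.
\end{proof}

\subsection{Translation modules}\label{transl}
Let $\nu$ be dominant and regular, and put $U_\nu=A(\fg_0,\nu)$. Take $\eta\in P$
such that $\nu+\eta$ is dominant, and let $E(\eta)$ be the simple finite
dimensional $\fg_0$-module with extremal weight $\eta$. Then
$E(\eta)\otimes U_\nu$ is a free right $U_\nu$-module, and $\fg_0$ acts on it
diagonally on the left. Let $T_\eta$ be its direct summand with generalized left
central character $\chi_{\nu+\eta}$. We need four facts about these projective
modules.

\smallskip
(a) The only weight $\eta'$ of $E(\eta)$ with $\nu+\eta'\in W(\nu+\eta)$ is
$\eta$; see \cite[Kap.~4]{Ja}.

(b) If $\lambda,\mu$ are dominant, have the same stabilizer in $W$ and differ by
an element of $P$, then translation gives a Morita equivalence between
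$A(\fg_0,\lambda)$ and $A(\fg_0,\mu)$; see \cite{BG}. In particular, for
$\eta\in P^+$ the module $T_\eta$ is an invertible
$(U_{\nu+\eta},U_\nu)$-bimodule.

(c) The algebra $U_\nu$ is a noetherian domain of finite global dimension
\cite{HS}. The group $K_0(U_\nu)$ is generated by the $T_\eta$, $\eta\in P^+$.
Indeed, by \cite{H1} localization identifies it with $K_0$ of the flag variety.
The latter is generated by the line bundles with dominant weight, and these
correspond to the $T_\eta$.

(d) Let $\alpha$ be a simple root of the integral root system of $\nu$, and let
$w_0$ be the longest element of the integral Weyl group. Denote by
$I_\alpha(\nu)\subset U_\nu$ the annihilator of the simple quotient of
$M_0(w_0s_\alpha\nu)$. For $\eta\in P^+$ the equivalence in (b) matches
$I_\alpha(\nu)$ with $I_\alpha(\nu+\eta)$. The Goldie rank of
$U_{\nu+\eta}/I_\alpha(\nu+\eta)$ equals
$$c_\alpha\langle\nu+\eta,\alpha^\vee\rangle,$$
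with a constant $c_\alpha>0$. This is a case of Joseph's theorem on Goldie rank
polynomials \cite{Jo}, \cite[Kap.~14]{Ja}. The simple module has
Gelfand--Kirillov dimension $N-1$, so its polynomial is a linear form, and this
form vanishes on the wall of $\alpha$.

\smallskip
The results of \ref{known} and \ref{transl} hold over every algebraically closed
field of characteristic zero.

\subsection{The Weyl polynomial}\label{poly}
Put
$$d(x)=\prod_{\alpha\in\Delta_0^+}
\frac{\langle x,\alpha^\vee\rangle}{\langle\rho_0,\alpha^\vee\rangle},\qquad
d_\xi(x)=d(x+\xi),\qquad \cL=\sum_{\eta\in\Lambda}\Z\,d_\eta\subset S(\fh).$$
Since $\Lambda$ is Zariski dense in $\fh^*$, the complex span $\cP$ of $\cL$ is
the span of $d$ and its derivatives of all orders. So $\cP$ is graded, and
$\cP=\C d\oplus\cP^-$, where $\cP^-$ is the part of degree less than $N$.

Write $\partial_\xi$ for the derivative along $\xi\in\fh^*$. If
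$\partial_\xi d=0$, then every root hyperplane is stable under translation by
$\C\xi$, so $\xi=0$. It follows that $\cP$ contains the constants and all linear
forms.

It also follows that each $h\in\cP$ has a unique expansion
$$h=r(h)\,d+\partial_{c(h)}d+(\text{terms of degree less than }N-1)$$
with $r(h)\in\C$ and $c(h)\in\fh^*$. The maps $r$ and $c$ are linear, and
$r(d_\xi)=1$, $c(d_\xi)=\xi$. If $d_\xi=\sum n_\eta d_\eta$ with integers
$n_\eta$, then $\sum n_\eta=1$ and $\xi=\sum n_\eta\eta$. Hence
\begin{equation}\label{coset}
d_\xi\in\cL\ \Longleftrightarrow\ \xi\in\Lambda .
\end{equation}

\section{Deformation of a Morita equivalence}\label{defo}

Let $R$ be the completion of $Z$ at $\lambda$, let $\fm$ be its maximal ideal,
and put $R_k=R/\fm^k$. Let $R'$ be the completion of $Z'$ at $\mu$.

\subsection{}\label{versal}
\begin{stm}{Lemma}
Let $D_k$, $k\geq1$, be flat $R_k$-algebras with $D_{k+1}\otimes_RR_k=D_k$ and
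$D_1=H'_\mu$. Then there are a local homomorphism $\psi:R'\to R$ and compatible
isomorphisms $H'\otimes_{Z',\psi}R_k\cong D_k$.
\end{stm}

\begin{proof}
The kernel of $D_{k+1}\to D_k$ is the square zero ideal
$\fm^k/\fm^{k+1}\otimes H'_\mu$. Since $HH^2(H',H'_\mu)=0$, the projection
$H'\to D_1$ lifts to compatible homomorphisms $H'\to D_k$. The induced maps
$H'\otimes R_k\to D_k$ are onto, because they are onto modulo the nilpotent ideal
$\fm R_k$. So $Z'$ maps into the centre of $D_k$.

The centre of $H'_\mu$ is $\C$, and induction on $k$ shows that the centre of
$D_k$ is $R_k$. This gives $\psi$, together with surjections
$H'\otimes_{Z',\psi}R_k\to D_k$. They are bijective modulo $\fm$ and their
targets are flat, so they are bijective.
\end{proof}

\subsection{}\label{setting}
Suppose now that $H_\lambda$ and $H'_\mu$ are Morita equivalent. This means that
$$H'_\mu\cong eM_n(H_\lambda)e$$
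for an idempotent $e$ which is {\em full}, that is, generates $M_n(H_\lambda)$ as
a two-sided ideal. An isomorphism is the case $n=1$, $e=1$.

Lift $e$ to compatible idempotents $e_k\in M_n(H\otimes_ZR_k)$. They are again
full. By Lemma~\ref{hopf} the algebras $e_kM_n(H\otimes_ZR_k)e_k$ are flat over
$R_k$. So Lemma~\ref{versal} gives $\psi:R'\to R$ and compatible isomorphisms
\begin{equation}\label{formal}
H'\otimes_{Z',\psi}R_k\cong e_kM_n(H\otimes_ZR_k)e_k .
\end{equation}

\subsubsection{}\label{psi}
\begin{stm}{Proposition}
The map $\psi$ is an isomorphism.
\end{stm}

\begin{proof}
Suppose that $\psi$ is not onto. Then it is not onto on cotangent spaces. So there
is a surjection $v:R\to\C[\delta]$, where $\delta^2=0$, such that $v\psi$ takes
values in $\C$. Put $H_v=H\otimes_{Z,v}\C[\delta]$.

By (\ref{formal}) there is an invertible $(H'_\mu[\delta],H_v)$-bimodule $X_v$
lifting $X=eH_\lambda^n$. As a left module it is projective, and so it is
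isomorphic to $X[\delta]$ by a map which is the identity modulo $\delta$. Passing
to endomorphism rings, we get a $\C[\delta]$-isomorphism
$H_v\cong H_\lambda[\delta]$ which is the identity modulo $\delta$.

The resulting homomorphism $H\to H_\lambda[\delta]$ has the form
$a\mapsto\bar a+\delta D(a)$, where $D:H\to H_\lambda$ is a derivation. Since
$HH^1(H,H_\lambda)=0$, this derivation is inner and vanishes on $Z$. Hence
$v(Z)\subset\C$, which contradicts the surjectivity of $v$.

Thus $\psi$ is onto and $\dim R'\geq\dim R$. By symmetry the dimensions are
equal. Since $R'$ is a domain, $\psi$ is bijective.
\end{proof}

\subsection{Generic arcs}\label{arcs}
Let $\Bbbk$ be an algebraic closure of the field of rational functions on
$\fh^*$. Put $\cO=\Bbbk[[s]]$ and $K=\cO[s^{-1}]$. A {\em generic arc through}
$\lambda$ is a point $x\in\fh^*\otimes\cO$ such that $x\equiv\lambda$ modulo $s$
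and the coordinates of $x$ are algebraically independent over $\C$. Evaluation at
$x$ makes $\cO$ a $Z$-algebra. Set
$$\widehat H_x=\varprojlim_k\,H\otimes_Z\cO/s^k\cO,\qquad
B_x=\widehat H_x[s^{-1}].$$
We give $B_x$ the $s$-adic topology.

\subsubsection{}\label{lift}
\begin{stm}{Corollary}
In the situation of \ref{setting} there are generic arcs $x$ through $\lambda$
and $y$ through $\mu$, a full idempotent $\hat e\in M_n(\widehat H_x)$ lifting
$e$, and an isomorphism of $\cO$-algebras
$$\widehat H'_y\cong\hat eM_n(\widehat H_x)\hat e .$$
\end{stm}

\begin{proof}
Let $t\in\fh^*\otimes\Bbbk$ be the tautological point, and take $x=\lambda+s^mt$
with $m\geq1$. Evaluation at $x$ is injective on formal power series at
$\lambda$, and hence on $R$. By Proposition~\ref{psi} the composite
$Z'\to R'\to R\to\cO$ is injective.

The algebra $S(\fh')$ is finite over $Z'$. By Puiseux's theorem, for suitable $m$
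the composite extends to a homomorphism $S(\fh')\to\cO$, that is, to a point $y$.
The extension is injective, since its kernel meets $Z'$ in zero. The reduction of
$y$ modulo $s$ lies in $\Gamma'\mu$, so we may assume that it is $\mu$. Now extend
scalars in (\ref{formal}) along $R_k\to\cO/s^k\cO$ and pass to the limit.
\end{proof}

\section{The lattice of traces}\label{traces}

By a {\em trace} on a topological $K$-algebra we mean a continuous $K$-linear
form which vanishes on commutators. A trace $\tau$ extends to matrices by summing
over the diagonal. For a projective module $Q$ given by an idempotent matrix $q$,
the value $\tau(Q):=\tau(q)$ depends only on $Q$.

Let $f\in M_n(B)$ be a full idempotent. Restriction is then a bijection from the
traces on $B$ to the traces on $fM_n(B)f$. Indeed, if $1=\sum a_ifb_i$, the
inverse sends $\tau$ to $m\mapsto\sum\tau(fb_ima_if)$. Projective modules which
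correspond under the Morita equivalence have the same trace and the same Goldie
rank (uniform dimension).

\subsection{}\label{lattice}
\begin{stm}{Theorem}
Let $x$ be a generic arc through an arbitrary weight $\lambda$. Then $B_x$ is
prime noetherian, and its traces form a one dimensional space over $K$. This
space has a generator $\tau$ with the following properties.
\begin{enumerate}
\item[(i)] For each projective $B_x$-module $Q$ there is a unique $h_Q\in\cL$
with $\tau(Q)=h_Q(x)$. The polynomials $h_Q$ generate $\cL$.
\item[(ii)] The Goldie rank of $Q$ is $r(h_Q)$.
\item[(iii)] For the free module of rank one,
$h_{B_x}=\sum_{\eta\in\Sigma}d_\eta$.
\end{enumerate}
\end{stm}

The proof occupies \ref{regular}--\ref{compare}. We first treat a regular weight
of $\fg_0$, and then show that $B_x$ is Morita equivalent to the algebra attached
to such a weight.

\subsection{}\label{regular}
Choose $\eta_0\in\Lambda$ such that $\nu=\lambda+\eta_0$ is dominant and regular,
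and put $z=x+\eta_0$. Let
$$C=\cU(\fg_0)\otimes_{\cZ(\fg_0)}\cO,$$
where $\cZ(\fg_0)$ acts by $\chi_z$. Let $\widehat C$ be the $s$-adic completion
of $C$, and put $C_K=C[s^{-1}]$ and $B=\widehat C[s^{-1}]$. Since $C$ is free
over $\cO$, the algebra $C_K$ is a dense subalgebra of $B$.

The element $s$ is a central non-zero-divisor in the Jacobson radical of
$\widehat C$, and $\widehat C/s\widehat C=U_\nu\otimes\Bbbk$. By \ref{transl}(c)
and \cite[7.3.7]{MR}, $\widehat C$ is a noetherian domain of finite global
dimension. So $B$ is a noetherian domain.

We have $\cU(\fg_0)=\cZ(\fg_0)\oplus[\cU(\fg_0),\cU(\fg_0)]$. The projection to
the first summand gives an $\cO$-linear form $C\to\cO$ which vanishes on
commutators. It extends to a trace on $B$. By density, every trace on $B$ is a
multiple of this one. Normalize $\tau$ by $\tau(1)=d(z)$.

\subsection{}\label{idem}
From now on Verma modules are taken over $K$. Let $E$ be a finite dimensional
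$\fg_0$-module. Since $z$ is generic, the Casimir element takes distinct values
on the modules $M_0(z+\eta)$, $\eta\in P$. Hence
$$E\otimes M_0(z)=\bigoplus_\eta M_0(z+\eta)^{\oplus\dim E_\eta}.$$
By \ref{known}(b), $C_K$ is simple and equals $\F(M_0(z),M_0(z))$. Therefore
\begin{equation}\label{endE}
\End E\otimes C_K=\F\bigl(E\otimes M_0(z),E\otimes M_0(z)\bigr).
\end{equation}
In particular, every $\fg_0$-linear projection of $E\otimes M_0(z)$ defines a
projective $B$-module. The formula for its trace is a case of Bernstein's trace
formula \cite{B}.

\subsubsection{}\label{one}
\begin{stm}{Lemma}
A projection onto a summand isomorphic to $M_0(z+\eta)$ defines a projective
$B$-module of Goldie rank one and trace $d(z+\eta)$.
\end{stm}

\begin{proof}
A decomposition of $E\otimes M_0(z)$ into Verma modules splits the free module
$E\otimes B$ into $\dim E$ non-zero summands. Since $B$ is a noetherian domain,
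each of them has rank one.

By (\ref{endE}), isomorphic Verma summands give isomorphic projective modules. So
it suffices to show that the projection $p_\eta$ onto the whole isotypic
component has trace $\dim E_\eta\cdot d(z+\eta)$.

This projection is the Lagrange interpolation polynomial in the Casimir element
acting diagonally. Its trace is therefore the value at $z$ of a rational function
on $\fh^*$. Evaluate this function at an integral weight $\xi$ which is far from
the walls of the dominant chamber and is not a zero of the denominators. With
$\xi$ in place of $z$, the form $\tau$ becomes the trace on the simple module $L$
of highest weight $\xi-\rho_0$, which has dimension $d(\xi)$. The interpolation
polynomial becomes the projection of $E\otimes L$ onto a sum of $\dim E_\eta$
simple modules of dimension $d(\xi+\eta)$. Such weights $\xi$ are Zariski dense,
and the formula follows.
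\end{proof}

\subsection{}\label{gens}
Let $\nu+\eta$ be dominant and take $E=E(\eta)$. The diagonal action of
$\cZ(\fg_0)\otimes\cO$ on $E\otimes C$ factors through a finite $\cO$-algebra. It
embeds in a product of copies of $\cO$ by means of the characters
$\chi_{z+\eta'}$, where $\eta'$ runs over the weights of $E$. Since $\cO$ is
complete, this algebra is the product of its localizations. By \ref{transl}(a),
the localization at $\chi_{\nu+\eta}$ involves only $\eta'=\eta$. Hence
\begin{equation}\label{integral}
p_\eta\in\End E(\eta)\otimes C .
\end{equation}
So $p_\eta$ defines a projective $\widehat C$-module $\widehat T_\eta$ lifting
$T_\eta\otimes\Bbbk$.

Reduction modulo $s$ is an isomorphism
$K_0(\widehat C)\to K_0(U_\nu\otimes\Bbbk)$. The map $K_0(\widehat C)\to K_0(B)$
is onto: a projective $B$-module is the localization of a finitely generated
$\widehat C$-module, and the latter has a finite projective resolution. By
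\ref{transl}(c), $K_0(B)$ is generated by the modules
$\widehat T_\eta[s^{-1}]$, $\eta\in P^+$.

Now $d(z+\eta)=d_{\eta_0+\eta}(x)$, and every $\eta\in P$ occurs in
Lemma~\ref{one}. Evaluation at $x$ is injective on polynomials. This proves (i)
and (ii) of Theorem~\ref{lattice} with $B$ in place of $B_x$.

\subsection{}\label{compare}
As a $\fg_0$-module, $M(x)$ is the direct sum of the $M_0(x+\eta)$,
$\eta\in\Sigma$. Choose $E$ having all the weights $\eta-\eta_0$ with
$\eta\in\Sigma$. Then $M(x)$ is the image of a $\fg_0$-linear projection $f$ of
$E\otimes M_0(z)$. By \ref{known}(b), (\ref{fibre}) and (\ref{endE}),
\begin{equation}\label{corner}
H\otimes_ZK=\F(M(x),M(x))=f(\End E\otimes C_K)f .
\end{equation}
The idempotent $f$ is full, because $C_K$ is simple.

The $K$-space (\ref{corner}) is spanned by $H\otimes_Z\cO$, and also by
$f(\End E\otimes C)f$. Both are finitely generated left modules over
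$\cU(\fg_0)\otimes\cO$. For the second one, note that $f$ commutes with the
diagonal copy of $\fg_0$, and that $\End E\otimes\cU(\fg_0)$ is generated by
$\End E$ under left multiplication by this copy. Hence each of the two modules
contains the other multiplied by a power of $s$, and they define the same
topology. Completing (\ref{corner}), we get
\begin{equation}\label{corner2}
B_x\cong f(\End E\otimes B)f .
\end{equation}

Thus $B_x$ is Morita equivalent to $B$. This gives the first assertion of
Theorem~\ref{lattice}, as well as (i) and (ii). Lemma~\ref{one} gives
$\tau(f)=\sum_{\eta\in\Sigma}d(x+\eta)$, which is (iii). \qed

\section{Rigidity of the Weyl polynomial}\label{weyl}

\subsection{}
Let $\fh^*=\bigoplus_j\fh^*_j$ be the decomposition according to the irreducible
components of $\Delta_0$, and write $\xi=\sum\xi_j$ for $\xi\in\fh^*$. Let
$\mathsf E_j$ be the Euler vector field of $\fh_j^*$. Then $\mathsf E_jd=N_jd$,
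where $N_j$ is the number of positive roots in the $j$-th component.

Consider the operators $v+g$ on the field $\C(\fh^*)$, where $v$ is a derivation
and $g$ is multiplication by a rational function. Those which preserve both $\cP$
and $\cP^-$ form a Lie algebra, which we denote by $\fa$.

\subsubsection{}\label{sym}
\begin{stm}{Lemma}
The Lie algebra $\fa$ is spanned by $1$, the $\mathsf E_j$ and the
$\partial_\xi$. In particular, $[\fa,\fa]=\{\partial_\xi:\ \xi\in\fh^*\}$.
\end{stm}

\begin{proof}
The listed operators lie in $\fa$. Since $\cP$ contains the constants and the
linear forms, the elements of $\fa$ have polynomial coefficients. The bracket
with $\sum\mathsf E_j$ gives a grading $\fa=\bigoplus_{k\geq-1}\fa_k$, and
$\fa_{-1}$ consists of the $\partial_\xi$.

Let $v+g\in\fa_0$. Then $g$ is a constant and $v$ is a linear vector field with
$vd\in\C d$. So each linear factor of $d$, that is, each coroot, is an
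eigenvector of $v$. If two coroots are neither orthogonal nor proportional, their
sum or their difference is a coroot, and so they have the same eigenvalue. Hence
$v$ is a linear combination of the $\mathsf E_j$.

Let $\theta\in\fa_1$. Then $\theta d=0$, since $\cP$ is zero in degree $N+1$.
Also $\theta\partial_\xi d=0$, since $\cP^-$ is zero in degree $N$. So
$[\partial_\xi,\theta]\in\fa_0$ kills $d$, and
$$[\partial_\xi,\theta]=\sum_ja_j(\xi)(\mathsf E_j-N_j)$$
for some linear forms $a_j$. The expression
$[\partial_\zeta,[\partial_\xi,\theta]]$ is symmetric in $\xi$ and $\zeta$, which
gives $a_j(\xi)\zeta_j=a_j(\zeta)\xi_j$.

If $\dim\fh_j^*\geq2$, this forces $a_j=0$. If $\dim\fh^*_j=1$, then $N_j=1$ and
$a_j=2c_jx_j$, where $x_j$ is a coordinate on $\fh_j^*$ and $c_j\in\C$. An
operator of positive degree is determined by its brackets with the
$\partial_\xi$. Therefore
$$\theta=\sum_jc_j\Bigl(x_j^2\frac{\partial}{\partial x_j}-2x_j\Bigr),$$
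where the sum is over the components of rank one. Then
$0=\theta d=-\bigl(\sum c_jx_j\bigr)d$, so $\theta=0$.

Finally, $[\partial_\xi,\fa_{k+1}]\subset\fa_k$, so $\fa_k=0$ for all $k\geq1$ by
induction.
\end{proof}

\subsection{}\label{key}
Keep the situation of \ref{setting}, and take $x,y,\hat e$ as in
Corollary~\ref{lift}. Let $h_e\in\cL$ be the polynomial attached by
Theorem~\ref{lattice} to the projective module $\hat eB_x^n$.

\medskip
\noindent\begin{stm}{Theorem}
There are an isomorphism $\sigma:\fh^*\to\fh'^*$ of the root systems $\Delta_0$
and $\Delta_0'$, and a vector $b\in\fh^*$, such that
$$\mu=\sigma(\lambda+b),\qquad b+\sigma^{-1}\Lambda'=\Lambda,\qquad
h_e=\sum_{\eta\in\Sigma'}d_{b+\sigma^{-1}\eta}\,.$$
\end{stm}

\begin{proof}
We have $B'_y\cong\hat eM_n(B_x)\hat e$. The trace $\tau$ restricts to $u\tau'$
for some $u\in K^\times$. By Theorem~\ref{lattice}, the Morita equivalence gives
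an isomorphism of groups $\Psi:\cL'\to\cL$ such that
\begin{equation}\label{Psi}
(\Psi h)(x)=u\,h(y),\qquad r(\Psi h)=r'(h),\qquad
\Psi\Bigl(\sum_{\eta\in\Sigma'}d'_\eta\Bigr)=h_e .
\end{equation}

Evaluation at $x$ and at $y$ embeds the fields $\C(\fh^*)$ and $\C(\fh'^*)$ in
$K$. The space $\cP^-$ is spanned by the elements $h\in\cL$ with $r(h)=0$. So
inside $K$ we have
$$u\cP'=\cP,\qquad u\cP'^-=\cP^- .$$
Each of the two fields is generated by the ratios of elements of the
corresponding space $\cP$ or $\cP'$. Hence the fields coincide, and they contain
$u=u\cdot1$.

It follows that $u\fa'u^{-1}=\fa$. By Lemma~\ref{sym}, for each $\zeta\in\fh'^*$
the operator
$$u\,\partial_\zeta\,u^{-1}=\partial_\zeta-u^{-1}\partial_\zeta(u)$$
is equal to $\partial_\xi$ for some $\xi\in\fh^*$, and $\zeta\mapsto\xi$ is a
linear bijection. Applying this operator to $1$, we see that $u\in\C^\times$. Thus
the coordinates $x$ and $y$ have the same constant vector fields. This means that
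$$y=\sigma(x+b)$$
for a complex linear isomorphism $\sigma$ and some $b\in\fh^*$. Reduction modulo
$s$ gives $\mu=\sigma(\lambda+b)$.

Take $\eta\in\Lambda'$. By (\ref{Psi}) the polynomial $\Psi d'_\eta$ has leading
term $u\,(d'\circ\sigma)$, and $r(\Psi d'_\eta)=1$. Therefore
$$u\,(d'\circ\sigma)=d,\qquad \Psi d'_\eta=d_{b+\sigma^{-1}\eta}.$$
This gives the formula for $h_e$. By (\ref{coset}) it also gives
$b+\sigma^{-1}\Lambda'\subset\Lambda$. The same argument for $\Psi^{-1}$ gives the
opposite inclusion. In particular, $\sigma P=P'$.

So the transpose of $\sigma$ is an isomorphism of coroot lattices. Since
$u\,(d'\circ\sigma)=d$, it matches the lines spanned by coroots. Every coroot
belongs to a basis of the coroot lattice, so the coroots are exactly the
primitive lattice vectors on these lines. Hence the transpose of $\sigma$ maps
the coroots onto the coroots, and $\sigma$ is an isomorphism of root systems.
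\end{proof}

\section{Main theorems}\label{main}

\subsection{Proof of Theorem A}
The condition is sufficient by \ref{known}.

Conversely, suppose that the superalgebras $A(\fg,\lambda)$ and $A(\fg',\mu)$ are
isomorphic. Then so are their crossed products with $\Z_2$. If $\lambda$ is
exotic, the centre of $A(\fg,\lambda)\rtimes\Z_2$ is $\C$, by (\ref{fibre}) and
Lemma~\ref{hopf}. If $\lambda$ is not exotic, the parity automorphism is either
trivial or given by conjugation by the involution
$T/(\lambda_1\cdots\lambda_l)$. The crossed product is then
$A(\fg,\lambda)\times A(\fg,\lambda)$. So either both weights are exotic or
neither is, and $H_\lambda\cong H'_\mu$ by (\ref{fibre}). For non-exotic weights
an ungraded isomorphism gives the same conclusion.

Apply Theorem~\ref{key} with $n=1$ and $e=1$. By Theorem~\ref{lattice}(iii),
$$\sum_{\eta\in\Sigma}d_\eta=\sum_{\eta\in\Sigma'}d_{b+\sigma^{-1}\eta}\,.$$
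Applying the map $r$ of \ref{poly}, we get $|\Sigma|=|\Sigma'|$. Applying the map
$c$, we get $0=|\Sigma'|\,b$. Thus $b=0$ and $\mu=\sigma\lambda$.

If $|\Sigma|=1$, then $\fg$ and $\fg'$ are Lie algebras, and $\sigma$ lifts to an
isomorphism between them. This isomorphism carries $\chi_\lambda$ to $\chi_\mu$.
If $|\Sigma|=2^l$ with $l\geq1$, then both $\fg$ and $\fg'$ are $\osp(1,2l)$.
Every automorphism of the root system $C_l$ lies in $W$, so $\mu\in W\lambda$ and
$\chi_\lambda=\chi_\mu$. \qed

\subsection{Proof of Theorem B}
Neither side of the equivalence changes if $\lambda$ or $\mu$ is replaced by a
conjugate under the Weyl group. If (i) and (ii) hold, then one element of $W'$
makes both $\sigma\lambda$ and $\mu$ dominant, and the two weights have the same
stabilizer. The algebras are then Morita equivalent by \ref{transl}(b).

Conversely, suppose that they are Morita equivalent, and take $\lambda$ dominant.
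Here $\Lambda=P$ and $\Lambda'=P'$. So Theorem~\ref{key} gives
$$\mu=\sigma(\lambda+b),\qquad b\in P,\qquad h_e=d_b .$$
This proves (i). To prove (ii), it is enough to show that for each simple root
$\alpha$ of the integral root system of $\lambda$,
\begin{equation}\label{sign}
\langle\lambda,\alpha^\vee\rangle\ \text{ and }\
\langle\lambda+b,\alpha^\vee\rangle\ \text{ are both positive or both zero.}
\end{equation}

\subsubsection{}
Keep the notation $\nu=\lambda+\eta_0$, $\widehat C$, $B$ of \ref{regular}. Let
$\overline C$ be the quotient of $\widehat C/s\widehat C=U_\nu\otimes\Bbbk$ by the
primitive ideal $I_\alpha(\nu)$, taken over $\Bbbk$.

For a projective $\widehat C$-module $Q$, let $r_\alpha(Q)\geq0$ be the Goldie
rank of the projective $\overline C$-module $Q\otimes_{\widehat C}\overline C$.
Let $h_Q\in\cL$ be the polynomial attached to $Q[s^{-1}]$. We claim that
\begin{equation}\label{goldie}
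r_\alpha(Q)=c_\alpha\bigl\langle r(h_Q)\lambda+c(h_Q),\,\alpha^\vee\bigr\rangle .
\end{equation}
Both sides are additive. By \ref{gens} it suffices to take $Q=\widehat T_\eta$
with $\eta\in P^+$. Then $h_Q=d_{\eta_0+\eta}$, so the right hand side is
$c_\alpha\langle\nu+\eta,\alpha^\vee\rangle$. By \ref{transl}(b),(d), the left
hand side is the Goldie rank of $U_{\nu+\eta}/I_\alpha(\nu+\eta)$, which is the
same number.

\subsubsection{}
Since $\lambda=\nu-\eta_0$ is dominant, we may take $E=E(-\eta_0)$ and
$f=p_{-\eta_0}$ in \ref{compare}. By (\ref{integral}) this idempotent lies in
$\End E\otimes C$. So the diagonal action of $\fg$ makes
$\Theta=\widehat T_{-\eta_0}$ an $(\widehat H_x,\widehat C)$-bimodule, and
$\Theta[s^{-1}]$ induces the Morita equivalence (\ref{corner2}).

Put $Q=\hat e\widehat H_x^n\otimes_{\widehat H_x}\Theta$. The $\widehat C$-modules
$\Theta$ and $Q$ are projective, with $h_\Theta=d$ and $h_Q=h_e=d_b$. By
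(\ref{goldie}),
$$r_\alpha(\Theta)=c_\alpha\langle\lambda,\alpha^\vee\rangle,\qquad
r_\alpha(Q)=c_\alpha\langle\lambda+b,\alpha^\vee\rangle .$$
Since $\hat e$ is full, each of the modules $\Theta$ and $Q$ is a direct summand
of a finite sum of copies of the other. Hence the non-negative integers
$r_\alpha(\Theta)$ and $r_\alpha(Q)$ are both positive or both zero. This is
(\ref{sign}), and Theorem~B follows. \qed

\end{document}
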